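\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,noend,boxed,noline]{algorithm2e}
\usepackage{hyperref}
\DontPrintSemicolon

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\mA}{\boldsymbol{A}}
\newcommand{\mB}{\boldsymbol{B}}
\newcommand{\mD}{\boldsymbol{D}}
\newcommand{\mF}{\boldsymbol{F}}
\newcommand{\mG}{\boldsymbol{G}}
\newcommand{\mH}{\boldsymbol{H}}
\newcommand{\mI}{\boldsymbol{I}}
\newcommand{\mJ}{\boldsymbol{J}}
\newcommand{\mL}{\boldsymbol{L}}
\newcommand{\mM}{\boldsymbol{M}}
\newcommand{\mP}{\boldsymbol{P}}
\newcommand{\mQ}{\boldsymbol{Q}}
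\newcommand{\mR}{\boldsymbol{R}}
\newcommand{\mS}{\boldsymbol{\Sigma}}
\newcommand{\mW}{\boldsymbol{W}}
\newcommand{\mY}{\boldsymbol{Y}}
\newcommand{\mZ}{\boldsymbol{Z}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\polylog}{polylog}

\title{Linear-Size Eulerian Sparsifiers\\ in Deterministic $O(m+n^{1+\delta})$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Eulerian sparsifiers underlie the fast algorithms for directed Laplacian systems and for random walks on directed graphs. Sachdeva, Thudi and Zhao [ICALP '24] constructed them with $n\eps^{-2}\log^2 n+n\eps^{-4/3}\log^{8/3}n$ edges (up to $\log\log n$ factors) in polynomial time, and with $O(n\eps^{-2}\log^3 n)$ edges in $m^{1+\delta}$ time. Peng, Sachdeva, Zhang and Zhao recently showed that $O(n\eps^{-2})$ edges suffice, and reached $O(n\eps^{-2}\log n)$ edges in nearly-linear time. All of these algorithms are randomized.

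We give fast deterministic constructions of linear size. For every constant $\delta>0$ there is a constant $C$ for which the following hold.
\begin{enumerate}
\item An $\eps$-Eulerian sparsifier with $O(n\eps^{-C})$ edges can be computed deterministically in $O(m^{1+\delta})$ time, for arbitrary positive weights.
\item For polynomially bounded integer weights, it can be computed deterministically in $O(m\eps^{-C}+n^{1+\delta})$ time.
\end{enumerate}
For fixed $\eps$ and $m\ge n^{1+\delta}$, the second result is optimal in both size and time. Both results extend to singular value approximation of arbitrary directed graphs.
\end{abstract}

\section{Introduction}

A spectral sparsifier of an undirected graph is a reweighted subgraph whose Laplacian quadratic form is within a factor $1\pm\eps$ of the original one. Spielman and Teng~\cite{ST11} introduced the notion on the way to fast Laplacian solvers. For a graph with $n$ vertices and $m$ edges, sampling by effective resistance gives $O(n\eps^{-2}\log n)$ edges in nearly-linear time~\cite{SS11}, and the optimal size is $\Theta(n\eps^{-2})$~\cite{BSS12}.

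Cohen et al.~\cite{CKPPRSV17} extended the notion to Eulerian directed graphs, in which weighted in-degree and out-degree agree at every vertex. Let $\mL_{\vec G}$ be the directed Laplacian of such a graph and $\mL_G$ its symmetric part. An \emph{$\eps$-Eulerian sparsifier} of $\vec G$ is an Eulerian graph $\vec H$, which we require to be a reweighted subgraph of $\vec G$, such that
\[
\bigl\|\mL_G^{+/2}(\mL_{\vec H}-\mL_{\vec G})\mL_G^{+/2}\bigr\|\le\eps .
\]
Chu et al.~\cite{CGPSSW18} obtained $O(n\eps^{-2}\log^4n)$ edges by pushing flow in a random direction around each of many short cycles, an operation known as toggling. Sachdeva, Thudi and Zhao~\cite{STZ24} improved this in two ways. They obtained $O(n\eps^{-2}\log^3n)$ edges in $m^{1+\delta}$ time for every constant $\delta>0$, and
\[
O\bigl(n\eps^{-2}\log^2n\,(\log\log n)^2+n\eps^{-4/3}\log^{8/3}n\bigr)
\]
edges in polynomial time. After further progress by Jambulapati et al.~\cite{JSSTZ25}, Peng, Sachdeva, Zhang and Zhao~\cite{PSZZ26} proved that sparsifiers with $O(n\eps^{-2})$ edges exist. They also computed sparsifiers with $O(n\eps^{-2}\log n)$ edges in $m\polylog n$ expected time.

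Each of these algorithms is randomized. The deterministic constructions of~\cite{LWZ25,WLZ26} take large polynomial time and lose logarithmic factors in the size. Even for undirected graphs, the recent deterministic algorithm of Li and Vaughn~\cite{LV26} takes time at least $n^2$. This leads to the following question.
\begin{quote}
Can Eulerian sparsifiers of linear size be found in linear time, and without randomness?
\end{quote}

Our first result keeps the $m^{1+\delta}$ running time of~\cite{STZ24} and removes both the randomness and all the logarithmic factors.

\begin{theorem}\label{thm:sparse}
For every constant $\delta>0$ there are a constant $C$ and a deterministic algorithm that, given a directed Eulerian graph with arbitrary positive weights and $\eps\in(0,1/2]$, returns an $\eps$-Eulerian sparsifier with $O(n\eps^{-C})$ edges in $O(m^{1+\delta})$ time.
\end{theorem}

Under the assumption on the weights made in~\cite{STZ24}, the dependence on $m$ becomes linear.

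\begin{theorem}\label{thm:main}
For every constant $\delta>0$ there are a constant $C$ and a deterministic algorithm that, given a directed Eulerian graph with polynomially bounded integer weights and $\eps\in(0,1/2]$, returns an $\eps$-Eulerian sparsifier with $O(n\eps^{-C})$ edges in $O(m\eps^{-C}+n^{1+\delta})$ time.
\end{theorem}

For fixed $\eps$, this answers the question whenever $m\ge n^{1+\delta}$: we get $O(n)$ edges in $O(m)$ time. In that range it improves on the randomized algorithms above in both size and time. Both theorems hold for singular value approximation of arbitrary directed graphs (Theorem~\ref{thm:formal}).

The dependence on $\eps$ is not optimal. The proofs give $C=2^{O(1/\delta)}$, so the randomized algorithms give sparser graphs once $\eps$ is below a small negative power of $\log n$. We do not know whether $O(n\eps^{-2})$ edges can be reached in deterministic almost-linear time.

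\subsection{Related works}

\paragraph{Sparsification.}
Short cycle decompositions were introduced in~\cite{CGPSSW18} and made faster in~\cite{LSY19,PY19}. Singular value approximation is due to Ahmadinejad et al.~\cite{APPSV23}. For unweighted directed graphs, Anand~\cite{Ana26} achieves it with $O(n\eps^{-2}\log n)$ edges in randomized nearly-linear time. The closest deterministic result is that of Li and Vaughn~\cite{LV26}. For undirected graphs with polynomially bounded weights, they obtain $n\eps^{-2}\log^{24+o(1)}n$ edges in $m^{1+o(1)}+n^2\eps^{-9/2}\polylog n$ time.

\paragraph{Directed Laplacian solvers.}
Peng and Song~\cite{PS22} reduce solving Eulerian Laplacian systems to Eulerian sparsification. Kyng, Meierhans and Probst Gutenberg~\cite{KMP22} gave a deterministic almost-linear time solver. It works with crude preconditioners and does not produce an $\eps$-sparsifier.

\paragraph{Discrepancy theory.}
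The sparsest constructions in~\cite{STZ24,JSSTZ25} rely on the partial colouring theorem of~\cite{BJM23}, and that of~\cite{PSZZ26} on the proof of the matrix Spencer conjecture~\cite{AS26}. We need partial colouring only on small subgraphs. There we follow the approach of Reis and Rothvoss~\cite{RR20}, in the deterministic form of Lau, Wang and Zhou~\cite{LWZ25}.

\subsection{Technical overview}

As in~\cite{CGPSSW18,STZ24}, we toggle edge-disjoint short cycles, and the task is to choose one sign per cycle. The usual pessimistic estimator for this choice is the trace of a matrix exponential, which takes quadratic time to evaluate in~\cite{LV26}. We replace it by a list of short scalar polynomials in the signs.

To bound the norm of a sparse signed matrix, we group the entries of each column into small bundles and apply Cauchy--Schwarz. This gives another sparse signed matrix, with one entry for each pair in a bundle. We only bundle entries whose row labels share a prefix, so the new matrix is block diagonal. After a constant number of steps it is diagonal, and hypercontractivity gives an estimator that makes all its entries small at once. The grouping by prefixes resembles the algorithm of Blum, Kalai and Wasserman~\cite{BKW03}.

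This bounds an ordinary operator norm, whereas we need a bound relative to $\mL_G$. When $m\ge n^{1+\delta}$, we bridge the gap by approximating every vector of potential differences using the columns of one sparse matrix. No graph partitioning is needed, and the running time is linear (Section~\ref{sec:dense}).

At constant degree the columns are too short to be bundled, so we first take a power of the error matrix. Its terms are walks, and the method requires that they spread out. We ensure this by removing all small dense subgraphs and treating them by partial colouring (Section~\ref{sec:colour}). On the remaining graph, three operator norms control the relative error (Section~\ref{sec:local}). Finally, we reduce general weights to unit weights without a logarithmic loss (Section~\ref{sec:weights}).

\section{Preliminaries}

\paragraph{General notation.}
Logarithms are to base 2. We fix an integer $r\ge2$, which will be $\Theta(1/\delta)$. Constants may depend on $r$ and on the exponent in a polynomial bound on the weights, except that the constant in an exponent $O(1/r)$ is absolute. We may assume that the input has sufficiently many vertices, since otherwise it is its own sparsifier.

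We count arithmetic operations at unit cost, including rounding a weight to a power of two or to a multiple of one. Diagonalizing a symmetric $k\times k$ matrix is charged $k^{O(1)}$, and is needed only in Section~\ref{sec:colour}. Radix sort orders $k$ integers of size $n^{O(1)}$ in $O(k+n)$ time.

\paragraph{Linear algebra.}
Matrices are in boldface, $\|\cdot\|$ is the Euclidean or operator norm, and $\mA^+$ is the pseudoinverse. By the \emph{Schur test}, a matrix whose absolute row sums are at most $a$ and absolute column sums at most $b$ has norm at most $\sqrt{ab}$.

\paragraph{Graphs and Laplacians.}
Let $\vec G=(V,E,w)$ be a directed graph, not necessarily Eulerian. After linear-time preprocessing the input has no loops, parallel edges or isolated vertices. Auxiliary graphs may have them. Paths, cycles, components and degrees ignore directions unless we say otherwise. For $e=(u,v)$ put $\nabla_ex=x_u-x_v$, and define
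\[
\En_w(x)=\sum_e w_e(\nabla_ex)^2,\qquad
\Lambda_f(x,y)=\sum_{e=(u,v)}f_e\,x_u\,\nabla_ey\quad(f\in\R^E).
\]
We write $\En$ when the weights are clear. The Laplacians are given by $y^\top\mL_{\vec G}x=\Lambda_w(x,y)$ and $x^\top\mL_Gx=\frac12\En_w(x)$.

A vector $f$ is a \emph{circulation} if $\sum_ef_e\nabla_ey=0$ for all $y$. In that case $\Lambda_f(x,y)$ does not change when a constant is added to $x$ or $y$. A circulation has \emph{error} $\eta$ with respect to $w$ if
\[
|\Lambda_f(x,y)|\le\eta\sqrt{\En_w(x)\En_w(y)}\qquad\text{for all }x,y.
\]
If $w$ is Eulerian, $f$ has error $\eps/2$ and $w+f\ge0$, then $w+f$ is an $\eps$-Eulerian sparsifier.

\begin{fact}\label{fact:basic}
\begin{enumerate}
\item A sum of circulations of error $\eta$ on edge-disjoint subgraphs has error $\eta$.
\item Suppose vertices are split into copies, among which their edges are distributed. A circulation of error $\eta$ on the split graph is one on the original graph.
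\item Suppose circulations $f_1,f_2,\dots$ are added in turn, keeping the weights nonnegative, and $f_k$ has error $\eta_k$ with respect to the current weights. If $\sum\eta_k\le1/4$, then $\sum f_k$ has error $2\sum\eta_k$ with respect to the initial weights.
\end{enumerate}
\end{fact}
\begin{proof}
The first part is Cauchy--Schwarz. For the second, use vectors that are constant on the copies of each vertex. For the third, a circulation satisfies $\En_{w+f}(x)-\En_w(x)=2\Lambda_f(x,x)$, so $\En$ grows by a factor at most $\prod(1+2\eta_k)\le2$.
\end{proof}

We call a graph \emph{bipartite} if no vertex is both a tail and a head. The \emph{bipartite lift} splits each vertex into a tail copy and a head copy. On a bipartite graph, a circulation sums to zero over the edges at each vertex. It therefore preserves the total weight, and $\Lambda_f(x,y)=-\sum_{e=(u,v)}f_ex_uy_v$.

\section{Eulerian sparsification via constant-length cycles}\label{sec:dense}

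In this section we reduce the number of edges to $n^{1+4/r}$ in linear time. We start with two tools for choosing signs, which are used again in Section~\ref{sec:local}. For a sign vector $s$ and a set $X$ of variables, write $s^X=\prod_{i\in X}s_i$.

\begin{definition}
A \emph{system} $\cM$ of degree $D$ on an index set $U$ is a list of \emph{terms} $\tau$. Each has a row $u_\tau\in U$, a column $v_\tau\in U$, a coefficient $a_\tau\in[-1,1]$ and a set $X_\tau$ of variables. Every row and every column has at most $D$ terms. The matrix of the system is
\[
\mM(s)=\frac1D\sum_\tau a_\tau s^{X_\tau}e_{u_\tau}e_{v_\tau}^\top .
\]
The system \emph{respects} a partition of $U$ if $u_\tau$ and $v_\tau$ always lie in the same block.

Suppose the terms are partitioned into \emph{bundles} of size $g$, each inside one column. The \emph{square} of $\cM$ is the system of degree $Dg$ that has, for each ordered pair of distinct terms $\tau,\tau'$ in a bundle, a term with row $u_\tau$, column $u_{\tau'}$, coefficient $a_\tau a_{\tau'}$ and set $X_\tau\triangle X_{\tau'}$.
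\end{definition}

\begin{lemma}\label{lem:square}
The following hold for every $s$.
\begin{enumerate}
\item Removing at most $\eta D$ terms from every row, or at most $\eta D$ terms from every column, changes $\mM(s)$ by at most $\sqrt\eta$ in norm.
\item The matrix $\mM'(s)$ of the square satisfies $\|\mM(s)\|^2\le\|\mM'(s)\|+1/g$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first part is the Schur test. For the second, let $x$ be a unit vector and $f_\tau=a_\tau s^{X_\tau}x_{u_\tau}$, so that $\sum_\tau f_\tau^2\le D$. A column contains at most $D/g$ bundles $B$. By Cauchy--Schwarz,
\[
\|\mM(s)^\top x\|^2\le\frac1{Dg}\sum_B\Bigl(\sum_{\tau\in B}f_\tau\Bigr)^2
=x^\top\mM'(s)x+\frac1{Dg}\sum_\tau f_\tau^2.\qedhere
\]
\end{proof}

For a polynomial $Q=\sum_X\widehat Q(X)s^X$, let $\|Q\|_2^2=\sum_X\widehat Q(X)^2$. The next lemma runs the inductive proof of Bonami's inequality~\cite{Bon70} as an algorithm.

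\begin{lemma}\label{lem:poly}
Let $Q_1,\dots,Q_K$ be multilinear polynomials of degree at most $q\ge1$, with $S$ monomials and variables in total. For an even integer $p\ge2$, one can find $s$ in $O(pq(S+K))$ time such that
$|Q_i(s)|\le K^{1/p}p^{q/2}\|Q_i\|_2$ for every $i$.
\end{lemma}
\begin{proof}
Discard zero polynomials. Let $\Phi(Q)=\sum_X(p-1)^{|X|}\widehat Q(X)^2$. Write $Q=Q'+s_jQ''$, where $Q',Q''$ do not contain $s_j$, and put $a=\Phi(Q')^{1/2}$ and $b=\Phi(Q'')^{1/2}$. Then $\Phi(Q)=a^2+(p-1)b^2$, and $\Phi(Q'\pm Q'')=a^2+b^2\pm2\theta$ for some $|\theta|\le ab$. By convexity and Bonami's two-point inequality,
\[
\frac12\sum_\pm\Phi(Q'\pm Q'')^{p/2}\le\frac{(a+b)^p+(a-b)^p}2\le\bigl(a^2+(p-1)b^2\bigr)^{p/2}=\Phi(Q)^{p/2}.
\]
So we can fix $s_1,s_2,\dots$ in turn without increasing $\sum_i(\Phi(\widetilde Q_i)/\Phi(Q_i))^{p/2}$, where $\widetilde Q_i$ is the current restriction of $Q_i$. This sum starts at $K$, and at the end $\Phi(\widetilde Q_i)=Q_i(s)^2$. This gives the bound.

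Store each polynomial as a trie of its monomials, with variables in decreasing order, built by radix sort. The next variable to be fixed occurs only at leaves, and fixing it merges these leaves into their parents. Each trie node is thus handled a constant number of times.
\end{proof}

\begin{lemma}\label{lem:certdense}
There is a constant $\gamma>0$ such that the following holds. Let $\cM$ be a system with $S$ terms, at most $n^4$ indices and degree $D\ge n^{1/r}$. Suppose each term has exactly one variable and each variable is in at most $\kappa$ terms. If $\eta\le1/2$ and $\kappa/\eta\le n^\gamma$, one can find $s$ with $\|\mM(s)\|=O(\eta)$ in $(S+n)(\kappa/\eta)^{O(1)}$ time.
\end{lemma}
\begin{proof}
Put $h=16r$, $b=\lceil n^{1/(4r)}\rceil$ and $g=\lceil\eta^{-2^h}\rceil$. Choose $\gamma$ so that $g,\kappa\le n^{1/(8r)}$. Label the indices by distinct strings in $[b]^h$, and let $\cP_j$ be the partition according to the first $j$ symbols.

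We build systems $\cM_0=\cM,\cM_1,\dots,\cM_h$. The system $\cM_j$ has degree $Dg^j$ and respects $\cP_j$. Each of its terms has exactly $2^j$ variables, and each variable is in at most $\kappa(2g)^j$ terms.

A term of $\cM_j$ shares a variable with fewer than $\kappa(4g)^j$ others. We can therefore greedily assign $\kappa(4g)^j$ \emph{types} so that terms of the same type have disjoint sets. Group the terms by column, type and the $(j+1)$st symbol of the row. Cut each group into bundles of size $g$, and remove the leftover terms. Each column loses at most $gb\kappa(4g)^j\le Dg^j/g$ terms. Let $\cM_{j+1}$ be the square of what remains. It has the stated properties, and Lemma~\ref{lem:square} gives
\[
\|\mM_j(s)\|\le2g^{-1/2}+\|\mM_{j+1}(s)\|^{1/2}.
\]

The matrix $\mM_h(s)$ is diagonal. Each entry is a polynomial $Q$ whose coefficients have total absolute value at most 1, and are each at most $2^h\kappa/D$ in absolute value. Hence $\|Q\|_2^2\le2^h\kappa/D\le n^{-1/(2r)}$. Lemma~\ref{lem:poly} with $p=32r$ gives $\|\mM_h(s)\|=O(n^{-1/(8r)})=O(1/g)$. Therefore $\|\mM(s)\|=O(g^{-2^{-h}})=O(\eta)$. Every system has at most $Sg^h$ terms, and the grouping is done by radix sort.
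\end{proof}

We turn to graphs. In the rest of this section $b=\lceil n^{1/r}\rceil$, and the vertices carry distinct labels in $[b]^r$. We need a short cycle decomposition in the sense of~\cite{CGPSSW18,LSY19,PY19}. At the present density, repeated pairing gives one. A \emph{closed trail} is a closed walk with distinct edges.

\begin{lemma}\label{lem:trails}
In $O(m+n)$ time one can find edge-disjoint closed trails of length $2^r$ that cover all but $2^rnb$ edges.
\end{lemma}
\begin{proof}
At level $j$ we have edge-disjoint trails of length $2^j$, and the two ends of each trail agree in their first $j$ symbols. At level 0 the trails are the edges. Pair up trails that have the same first vertex and whose last vertices have the same $(j+1)$st symbol. Join each pair at the common vertex. At most $nb$ trails stay unpaired, and we discard them. At level $r$ all trails are closed.
\end{proof}

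The next lemma converts error relative to $\En$ into an ordinary operator norm. It replaces stars by expanders, as in the derandomized square of Rozenman and Vadhan~\cite{RV05}.

\begin{lemma}\label{lem:represent}
Let $(V,E)$ be an unweighted graph, $\eta\in(0,1/2]$ and $D=b^2$. For some $\kappa=\eta^{-O(1)}$, one can find in $(m+n)\eta^{-O(1)}$ time a set $E'$ of all but $rnb^3$ edges and a matrix $\mF\in[0,1]^{E'\times U}$ with $|U|\le\kappa m$ such that:
\begin{enumerate}
\item $\mF$ has at most $\kappa$ nonzero entries in each row and at most $D$ in each column;
\item for every $x\in\R^V$ there is $\xi\in\R^U$ with
\[
D\|\xi\|^2\le\kappa\,\En(x)\quad\text{and}\quad\sum_{e\in E'}\bigl(\nabla_ex-(\mF\xi)_e\bigr)^2=O(\eta^2)\,\En(x).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The Gabber--Galil graph on $b^2$ vertices is 8-regular, and its nontrivial eigenvalues have absolute value at most $5\sqrt2$ (see~\cite[Section 8]{HLW06}). A power of it is a $g$-regular graph on $[D]$, with $g=\eta^{-O(1)}$, whose nontrivial eigenvalues have absolute value at most $\eta g$. We write $k\sim i$ for its adjacency relation, counted with multiplicity.

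We build edge sets $E_0=E,E_1,\dots,E_r$ such that the ends of each edge of $E_j$ agree in their first $j$ symbols. Group the edges of $E_j$ by their tail and the $(j+1)$st symbol of their head. Cut each group into \emph{stars} of exactly $D$ edges. At most $nbD$ edges are left over. In a star with edges $(u,v_1),\dots,(u,v_D)$, give $(u,v_i)$ the $g$ \emph{children} $(v_k,v_i)$ with $k\sim i$. The children form $E_{j+1}$.

Fix $x$ and a star $B$. Let $\bar x$ be the mean of the $x_{v_i}$, and put $\xi_B=x_u-\bar x$ and $\sigma_B=\sum_i(x_{v_i}-\bar x)^2$. Then
\begin{equation}\label{eq:star}
x_u-x_{v_i}=\xi_B+\frac1g\sum_{k\sim i}(x_{v_k}-x_{v_i})+\rho_i,
\qquad\text{where }\rho_i=\bar x-\frac1g\sum_{k\sim i}x_{v_k}.
\end{equation}
The eigenvalue bound gives $\sum_i\rho_i^2\le\eta^2\sigma_B$. The sum of $(\nabla_ex)^2$ over $B$ is $D\xi_B^2+\sigma_B$, and over the children of $B$ it is at most $4g\sigma_B$. By induction, the stars $B$ in $E_j$ satisfy
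\begin{equation}\label{eq:level}
\sum_B(D\xi_B^2+\sigma_B)\le(4g)^j\,\En(x).
\end{equation}

Let $E'$ consist of the edges of $E$ that are not left over and have no left over descendant. Each edge has one ancestor in $E$, so at most $rnbD$ edges are excluded. Let $U$ be the set of all stars. For a star $B$ in $E_j$, let $\mF_{eB}$ be the fraction of the $g^j$ descendants of $e$ in $E_j$ that lie in $B$. With $\kappa=r(4g)^r$, the bounds on $\mF$, $|U|$ and $\|\xi\|$ follow.

The edges of $E_r$ are loops. Iterating \eqref{eq:star} therefore shows that $\nabla_ex-(\mF\xi)_e$ is the sum, over $j<r$, of the mean of $\rho$ over the descendants of $e$ in $E_j$. By convexity and \eqref{eq:level}, the squares of the level-$j$ means sum to at most $4^j\eta^2\En(x)$.
\end{proof}

We can now analyze one round of toggling.

\begin{lemma}\label{lem:denseround}
There is a constant $\gamma>0$ such that the following holds. Given a graph with $n^{1+4/r}\le m\le n^2$ edges and polynomially bounded integer weights $w$, and $\eta\in[n^{-\gamma},1/2]$, one can find in $m\eta^{-O(1)}$ time an integral circulation $f$ of error $O(\eta)$ such that $w+f$ is nonnegative and has at least $m/2^{r+2}$ zeros.
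\end{lemma}
\begin{proof}
We treat each of the $O(\log n)$ weight classes $[2^{a-1},2^a)$ separately. Let $\En$ refer to the class with unit weights. Apply Lemma~\ref{lem:represent} to the class, and then Lemma~\ref{lem:trails} to $E'$. For each trail $C$, let $f_C$ be the circulation around $C$ that cancels a lightest edge of $C$. We take $f=\sum_Cs_Cf_C$. For every choice of signs, $f$ is integral and $w+f\ge0$.

To evaluate $\Lambda_{f_C}(x,y)$, shift $x$ to vanish at one vertex of $C$. Every value of $x$ on $C$ is then a signed sum of distinct differences $\nabla_ex$ with $e\in C$. Hence there are $\sigma_{ee'}\in[-1,1]$ with
\[
\Lambda_f(x,y)=2^a\sum_Cs_C\sum_{e,e'\in C}\sigma_{ee'}\nabla_ex\,\nabla_{e'}y
=2^a(\nabla x)^\top\mS(s)\nabla y.
\]
The matrix $\mS(s)$ is block diagonal and has norm at most $2^r$. Let $\xi,\xi'$ be the vectors that Lemma~\ref{lem:represent} assigns to $x,y$. Replacing $\nabla x,\nabla y$ by $\mF\xi,\mF\xi'$ changes the right side by $O(2^a\eta)\sqrt{\En(x)\En(y)}$.

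We have $\mF^\top\mS(s)\mF=2^r\kappa D\,\mM(s)$ for a system of degree $2^r\kappa D$. It has a term with variable $C$ for each nonzero product $\mF_{eB}\sigma_{ee'}\mF_{e'B'}$ with $e,e'\in C$. Each variable is in at most $4^r\kappa^2$ terms. For small $\gamma$, Lemma~\ref{lem:certdense} gives $s$ with $\|\mM(s)\|=O(\eta/\kappa^2)$. Then
\[
|\xi^\top\mF^\top\mS(s)\mF\xi'|\le O(\eta/\kappa)\,D\|\xi\|\|\xi'\|\le O(\eta)\sqrt{\En(x)\En(y)}.
\]
So $f$ has error $O(\eta)$ on the class, and Fact~\ref{fact:basic} combines the classes.

Replacing $s$ by $-s$ if necessary, at least half of the trails in each class lose an edge. The trails cover $m-O(nb^3\log n)\ge m/2$ edges in total.
\end{proof}

\begin{theorem}\label{thm:dense}
There is a constant $\gamma>0$ such that the following holds. Given a bipartite graph with $m\le n^2$ edges and polynomially bounded integer weights $w$, and $\eps\in[n^{-\gamma},1/2]$, one can find in $m\eps^{-O(1)}$ time a circulation $f$ of error $\eps$ such that $w+f$ is nonnegative and has at most $n^{1+4/r}$ nonzero entries.
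\end{theorem}
\begin{proof}
While more than $n^{1+4/r}$ edges remain, apply Lemma~\ref{lem:denseround}. In round $k$ use $\eta=c\eps/k^2$ for a small constant $c$. The weights stay integral and their total does not change. There are $O(\log n)$ rounds, so $\eta$ stays in the permitted range when $\gamma$ is small. Fact~\ref{fact:basic} bounds the error by $\eps$. The running time is $\sum_{k\ge1}m(1-2^{-r-2})^{k-1}(k^2/\eps)^{O(1)}=m\eps^{-O(1)}$.
\end{proof}

\section{Sparsification via partial colouring}\label{sec:colour}

Here we give a polynomial-time procedure, which will be run only on small subgraphs. An entry of $z\in[-1,1]^E$ is \emph{fractional} if it is not $\pm1$. The first lemma is a version of the deterministic walk of~\cite{LWZ25} for several subspaces at once, written with the barriers of~\cite{BSS12}.

\begin{lemma}\label{lem:walk}
Let $\mathcal H\subseteq\R^m$ be a subspace of codimension at most $k$. Let $S_j\subseteq\R^m$ be finitely many nonzero subspaces, and let $k_j$ be positive integers. In time polynomial in $m$ and $\sum_jk_j$, one can find $z\in\mathcal H\cap[-1,1]^m$ with at most $k+1+4\sum_jk_j$ fractional entries such that, for every $j$,
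\[
\Bigl|\sum_ez_ef_eg_e\Bigr|\le\frac{9\sqrt{m\dim S_j}}{k_j}\,\|f\|\|g\|\qquad\text{for all }f,g\in S_j.
\]
\end{lemma}
\begin{proof}
We keep one barrier for each $j$ and each sign $\pm$. Let $v_e$ be the projection of the $e$th basis vector onto $S_j$, so that $\sum_ev_ev_e^\top$ is the identity $\mI$ on $S_j$. Put $\mA(z)=\pm\sum_ez_ev_ev_e^\top$ and $\Psi=k_j\sqrt{\dim S_j/m}\le k_j$. We maintain $\lambda$ such that $\mR=(\lambda\mI-\mA(z))^{-1}$ is positive definite and $\Tr\mR\le\Psi$. Initially $z=0$ and $\lambda=\sqrt{m\dim S_j}/k_j$.

Let $\mQ$ be the positive semidefinite matrix of the quadratic form $h\mapsto\|\mR\mA(h)\mR^{1/2}\|_F^2$. Its diagonal entries are $(v_e^\top\mR^2v_e)(v_e^\top\mR v_e)$. By Cauchy--Schwarz,
\[
\Tr\mQ^{1/2}\le\sum_e\sqrt{\mQ_{ee}}\le\sqrt{\Psi\Tr\mR^2}.
\]
So at most $k_j$ eigenvalues of $\mQ$ exceed $\Psi\Tr\mR^2/k_j^2$.

While too many entries are fractional, there is a unit vector $h\in\mathcal H$, supported on them and orthogonal to $z$, that satisfies the following for every barrier: $\Tr\mR^2\mA(h)=0$, and $h$ is orthogonal to the eigenvectors of $\mQ$ with those large eigenvalues. Add $\eta h$ to $z$, for the largest $\eta\le1/(8\max_jk_j)$ that keeps $z$ in the cube. Increase each $\lambda$ by the corresponding $\xi=8\eta^2\Psi/k_j^2$.

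Put $\mH=\eta\mA(h)-\xi\mI$. Since $\eta\Psi$ and $\xi\Psi$ are at most $1/8$, we have $\|\mR^{1/2}\mH\mR^{1/2}\|\le1/4$. So $\mR$ stays positive definite. As $(1-t)^{-1}\le1+t+2t^2$ for $|t|\le1/2$, its trace increases by at most
\[
\Tr\mR^2\mH+2\|\mR\mH\mR^{1/2}\|_F^2\le\Bigl(-\xi+\frac{4\eta^2\Psi}{k_j^2}+4\xi^2\Psi\Bigr)\Tr\mR^2\le0.
\]
Over the whole walk, $\sum\eta^2=\|z\|^2\le m$. Thus $\lambda$ increases by at most $8\sqrt{m\dim S_j}/k_j$, which gives the bound. Each step has full length or makes a new entry $\pm1$, so there are polynomially many steps.
\end{proof}

Next we make small eigenvalues rare. The proof adapts the level set argument of Alev et al.~\cite{AALO18}, also used in~\cite{PSZZ26}, from $\mL^+$ to its square. Here $\mL$ denotes the matrix of the quadratic form $\En$.

\begin{lemma}\label{lem:sweep}
Given an unweighted graph with $n$ vertices and degrees at most $d$, and $\beta\in(0,1]$, one can delete $O(\beta nd)$ edges in polynomial time so that the remaining graph satisfies $\Tr\bigl((d\mL^+)^2\bigr)=O(n\beta^{-4})$.
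\end{lemma}
\begin{proof}
Call a nonempty subset $S$ of a component \emph{sparse} if it contains at most half of the component and fewer than $\beta d|S|^{4/5}$ edges leave it. For each vertex $u$, sort its component by the entries of $x=(d\mL^+)^2e_u$. If a prefix or suffix $S$ is sparse, delete the edges leaving it and start again. Charge $\beta d|S|^{-1/5}$ to each vertex of $S$. The sets for which a given vertex is charged at least halve each time, so the total charge is $O(\beta nd)$.

At the end, fix $u$ in a component of size $n'\ge2$. Let $x_1\ge\dots\ge x_{n'}$ be the sorted entries, and put $\psi=\|d\mL^+e_u\|=\|\mL x\|/d$. Let $k\le n'/2$. The drops of $x$ along the edges leaving the first $k$ vertices sum to $\sum_{i\le k}(\mL x)_i\le d\psi\sqrt k$. There are at least $\beta dk^{4/5}$ such edges, so at least half of them have drop at most $2\psi k^{-3/10}/\beta$. These reach at least $\beta k^{4/5}/2$ distinct vertices. Hence
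\[
x_{k+\lceil\beta k^{4/5}/2\rceil}\ge x_k-2\psi k^{-3/10}/\beta .
\]
Iterate this from $k=1$ until $k>n'/2$. There are $O(2^{i/5}/\beta)$ steps with $2^i\le k<2^{i+1}$, so the total drop is $O(\psi/\beta^2)$. The same argument from the other end gives $x_1-x_{n'}=O(\psi/\beta^2)$. The vector $x$ has mean zero on the component, and its entry at $u$ is $\psi^2$. Thus $\psi=O(\beta^{-2})$. Summing $\psi^2$ over $u$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem:small}
Given an unweighted bipartite graph with $n$ vertices and degrees at most $d$, one can find a circulation $z\in[-1,1]^E$ with $O(nd^{9/10})$ fractional entries and error $O(d^{-1/10})$. The running time is a fixed polynomial in $nd$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:sweep} with $\beta=d^{-1/10}$, put $z=0$ on the deleted edges, and work in the remaining graph. For $j\ge0$, let $V_j$ be the span of the eigenvectors of $\mL/d$ with eigenvalue in $(0,2^{1-j}]$. Then $\dim V_j=O(n\beta^{-4}4^{-j})$, so only $O(\log(2nd))$ of these spaces are nonzero. For those, let $S_j$ be spanned by the edge vectors $(x_u)_{(u,v)\in E}$ and $(x_v)_{(u,v)\in E}$ with $x\in V_j$.

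Apply Lemma~\ref{lem:walk} with $\mathcal H$ the space of circulations and $k_j=\lceil\beta nd\,2^{-j/4}\rceil$. There are $O(\beta nd)$ fractional entries, and the factor for $S_j$ is $\eps_j=O(\beta^{-3}d^{-1/2}2^{-3j/4})$.

We may assume $x,y\in V_0$, since constants on components do not affect $\Lambda_z$. Let $x^j$ be the part of $x$ with eigenvalues in $(2^{-j},2^{1-j}]$, and define $y^j$, $y^{\ge j}$ and $x^{>j}$ accordingly. Since $z$ sums to zero at every vertex,
\[
\Lambda_z(x,y)=\sum_j\sum_{e=(u,v)}z_e\bigl(x^j_u\,\nabla_ey^{\ge j}-y^j_v\,\nabla_ex^{>j}\bigr).
\]
All four edge vectors in the $j$th summand lie in $S_j$. We have $\sum_e(x_u^j)^2\le d\|x^j\|^2\le2^j\En(x)$ and $\En(y^{\ge j})\le\En(y)$, and the same bounds with the roles exchanged. So the error is at most $2\sum_j2^{j/2}\eps_j=O(d^{-1/5})$.
\end{proof}

\section{Sparsification via local sparsity}\label{sec:local}

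In this section we prove a fast version of Lemma~\ref{lem:small}. Throughout, $N$ is a sufficiently large upper bound on the number of vertices. We use two deterministic graph algorithms, stated for constant $r$ and unweighted undirected graphs with $m$ edges.

\begin{theorem}[\cite{CGLNPS20}]\label{thm:expander}
Given $\beta\in(0,1]$, one can delete at most $\beta m$ edges in $O(m^{1+O(1/r)})$ time so that every remaining component has conductance at least $\beta/\polylog m$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{Chu21}}]\label{thm:apsp}
There is a data structure for edge deletions, with total update time $O(m^{1+O(1/r)})$, that answers distance and shortest path queries within a factor $\alpha=\polylog m$. A query takes $O(\log m)$ time, plus time linear in the length of the returned path.
\end{theorem}

\begin{lemma}\label{lem:cycles}
In a loopless graph with $n\le N$ vertices and $m\le N^2$ edges, one can find edge-disjoint cycles of length at most $L=\polylog N$ that cover all but $2n$ edges, in $(m+n)N^{O(1/r)}$ time.
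\end{lemma}
\begin{proof}
First pair off parallel edges as cycles of length two. Then take any remaining edge, delete it, and query the distance between its ends. If the estimate is at most $2\alpha\log N$, obtain a path, make it simple, record the cycle and delete the path. Otherwise leave the edge uncovered. The uncovered edges contain no cycle of length at most $2\log N+1$, because the first of its edges to be processed would have been covered. A graph with more than $2n$ edges has a subgraph of minimum degree 3, and hence such a cycle.
\end{proof}

We need an analogue of Lemma~\ref{lem:certdense} for systems whose terms are long walks. A variable can now lie in a large fraction of the terms of a column, so we cannot insist on disjoint sets in a bundle. Instead we keep the overlaps small, by choosing the partitions adaptively.

\begin{lemma}\label{lem:certsparse}
For every constant integer $h\ge4$ there is $c_0>0$ such that the following holds, with $b=\lceil N^{1/h}\rceil$. Let $\cM$ be a system of degree $D$ on $n\le N$ indices, all of whose terms satisfy $1\le|X_\sigma|\le c_0\log N$. Suppose that for every set $S$ of at most $\log N$ variables and every $\theta\in[\frac1{2h},\frac12]$,
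\begin{equation}\label{eq:spread}
\#\{\sigma:|X_\sigma\cap S|\ge\theta|X_\sigma|\}\le b^{-8\theta}D .
\end{equation}
Then one can find $s$ with $\|\mM(s)\|\le N^{-c_0}$ in $nD^2b^2\polylog N$ time. For three such systems, one $s$ can be found for all of them, within the sum of the running times.
\end{lemma}
\begin{proof}
We may assume $\cM$ is nonempty, and then \eqref{eq:spread} gives $D\ge b^4$. Put $\theta=1/(2h)$, $\eta=b^{-4/h}$, $g=\lceil\eta^{-1/4}\rceil$ and $D_j=Dg^j$. Note that $D_h=O(Db)$. We build systems $\cM_0=\cM,\dots,\cM_h$ with the following properties.
\begin{enumerate}
\item[(i)] $\cM_j$ has degree $D_j$ and respects a partition $\cP_j$ into blocks of size at most $b^{h-j}$.
\item[(ii)] Its sets $X_\tau$ have size at most $2^jc_0\log N$. This is at most $\log N$ for small $c_0$.
\item[(iii)] Each term $\tau$ has an \emph{anchor} $\sigma(\tau)\in\cM$ with $|X_{\sigma(\tau)}\setminus X_\tau|\le j\theta|X_{\sigma(\tau)}|$. At most $g^j$ terms have the same anchor.
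\end{enumerate}
In $\cM_0$ each term is its own anchor and there is one block.

By (iii), $X_\tau$ contains at least half of $X_{\sigma(\tau)}$. So by \eqref{eq:spread}, at most $b^{-4}D_j$ terms of $\cM_j$ have the same set. Say that $\tau$ \emph{harms} $\tau'$ if $|X_\tau\cap X_{\sigma(\tau')}|\ge\theta|X_{\sigma(\tau')}|$. Again by \eqref{eq:spread}, each term harms at most $\eta D_j$ terms.

\emph{Heavy entries.} Call a position $(u,v)$ heavy if it has $k>b^{-2}D_j$ terms. The sum $Q$ of $a_\tau s^{X_\tau}$ over these terms has $\|Q\|_2^2\le kb^{-4}D_j\le(k/b)^2$. We record $Q$ and remove the terms. We do this for every $j\le h$. The next two steps are for $j<h$.

\emph{The next partition.} For indices $u\ne u'$, let $\omega(u,u')$ count the pairs $\tau,\tau'$ in a common column, with rows $u,u'$, such that $\tau$ harms $\tau'$. Then $\sum_{u'}\omega(u,u')\le\eta D_j^2$. Colour the indices one at a time with $b$ colours, each time adding the least monochromatic $\omega$-weight. At most a $1/b$ fraction of the weight becomes monochromatic. So at least half of the indices $u$ satisfy
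\begin{equation}\label{eq:defect}
\sum_{u'\text{ of the same colour as }u}\omega(u,u')\le2\eta D_j^2/b .
\end{equation}
These keep their colours, and we repeat on the others with new colours. In the end \eqref{eq:defect} holds for all $u$, with $O(b\log N)$ colours. Split the blocks of $\cP_j$ by colour, and then into as few pieces of size at most $b^{h-j-1}$ as possible. This is $\cP_{j+1}$. Each block of $\cP_j$ has $O(b\log N)$ pieces.

\emph{Bundles.} Draw an arc from $\tau$ to $\tau'\ne\tau$ if they have the same column, their rows are in the same block of $\cP_{j+1}$, and $\tau$ harms $\tau'$. By \eqref{eq:defect} and the removal of heavy entries, the terms of any one row have at most $2\eta D_j^2/b+D_j^2/b^2\le3\eta D_j^2/b$ outgoing arcs. Remove the terms of out-degree more than $\Delta=\sqrt\eta D_j/b\ge1$. Each row loses at most $3\sqrt\eta D_j$ terms.

Every subgraph of the remaining graph on terms has a vertex of degree at most $2\Delta$. So we can assign at most $3\Delta$ types such that no arc joins two terms of the same type. Group the terms by column, type and the block of $\cP_{j+1}$ containing the row. Cut each group into bundles of size $g$, and remove the leftover terms. Each column loses $O(g\Delta b\log N)=O(\eta^{1/4}\log N)D_j$ terms.

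Let $\cM_{j+1}$ be the square of what remains, and give the pair $(\tau,\tau')$ the anchor $\sigma=\sigma(\tau)$. Properties (i) and (ii) are clear. Property (iii) holds because $\tau'$ does not harm $\tau$, and
\[
X_\sigma\setminus(X_\tau\triangle X_{\tau'})\subseteq(X_\sigma\setminus X_\tau)\cup(X_\sigma\cap X_{\tau'}).
\]

\emph{Signs.} Even for three systems, at most $N^3$ polynomials are recorded. Their degree is at most $q=2^hc_0\log N$. Apply Lemma~\ref{lem:poly} with $p=12h$. For small $c_0$ we have $N^{3/p}p^{q/2}\le b^{1/2}$, so a recorded polynomial with $k$ terms has $|Q(s)|\le kb^{-1/2}$. By the Schur test, the heavy part of each $\mM_j(s)$ has norm at most $b^{-1/2}$. The rest of $\mM_h(s)$ is diagonal, with norm at most $b^{-2}$. By Lemma~\ref{lem:square}, for some $\zeta=O(\eta^{1/8}\sqrt{\log N})$,
\[
\|\mM_h(s)\|\le\zeta,\qquad\|\mM_j(s)\|\le\zeta+\|\mM_{j+1}(s)\|^{1/2}\quad(j<h).
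\]
Hence $\|\mM(s)\|=O(\zeta^{2^{-h}})\le N^{-c_0}$ for small $c_0$. The running time is dominated by examining all pairs of terms in each column.
\end{proof}

We now set the parameters for an unweighted bipartite graph with $n\le N$ vertices and degrees at most $d$. Let $h=2000r$ and take $c_0$ from Lemma~\ref{lem:certsparse}. Assume that the integer $d$ is at least a large constant and at most $N^{1/(400hr)}$. Put
\[
c_1=\tfrac12\min\{c_0,\tfrac1{50}\},\qquad\beta=d^{-c_1/10},\qquad
R=\Bigl\lfloor\frac{\log N}{r\log d}\Bigr\rfloor,\qquad t=\Bigl\lfloor\frac R{200h}\Bigr\rfloor .
\]
Then $N^{1/(2r)}\le d^R\le N^{1/r}$, $t\ge2$ and $d^t=N^{\Omega(1)}$. The procedure is Algorithm~\ref{alg:unit}.

\begin{algorithm}[ht]
\caption{Partial colouring of an unweighted bipartite graph}\label{alg:unit}
For each vertex in turn, take the subgraph induced by the ball of radius $R$ around it in the current graph. Remove the edges of its largest subgraph of minimum degree at least $\sqrt d$, and call them a \emph{dense piece}.\;
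In each dense piece, split the vertices into as few copies of degree at most $\lceil\sqrt d\rceil$ as possible, and define $z$ by Lemma~\ref{lem:small}.\;
Apply Theorem~\ref{thm:expander} with parameter $\beta$ to the remaining graph. Then repeatedly delete vertices of degree less than $\beta d$. Call the result $K$.\;
Find cycles in $K$ by Lemma~\ref{lem:cycles}. Let $f_C$ alternate between $1$ and $-1$ along the cycle $C$.\;
Choose $s$ by Lemma~\ref{lem:three}. Outside the dense pieces, set $z=\sum_Cs_Cf_C$.\;
\end{algorithm}

Let $\mA$ be $1/d$ times the symmetric adjacency matrix of $K$. After line 1, no ball of radius $R$ contains a subgraph of minimum degree at least $\sqrt d$. Such a ball can therefore be oriented with out-degrees at most $\sqrt d$. By the Schur test, its adjacency matrix has norm at most $2d^{3/4}\le d^{4/5}$. Hence
\begin{equation}\label{eq:local}
\|\mA^je_u\|\le d^{-j/5}\qquad\text{for all }u\text{ and }j\le R .
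\end{equation}
Let $\mW$ be the transition matrix of the simple random walk on $K$, and $\mP=\beta\mW$. Each edge contributes at most $1/d$ to an entry of $\mP$. Define
\[
\mY_C=\frac1d\sum_{e=(u,v)\in C}f_C(e)\,(e_ue_v^\top+e_ve_u^\top),\qquad
\mY=\sum_Cs_C\mY_C,\qquad
\mZ=\sum_{C\ne C'}s_Cs_{C'}\mY_C\mY_{C'} .
\]

\begin{lemma}\label{lem:three}
In $nN^{O(1/r)}$ time one can find $s$ such that
\[
\|\mY\|\le d^{-c_1},\qquad\|(\mP^t)^\top\mY\mP^t\|\le d^{-2c_1t},\qquad\|(\mP^t)^\top\mZ\mP^t\|\le d^{-2c_1t}.
\]
\end{lemma}
\begin{proof}
Let $\mB$ be one of these three symmetric matrices, and let $p$ be $1$, $2t+1$ or $2t+2$ respectively. Put $k=\lfloor R/p\rfloor\ge64h$, $\ell=kp\in[R/2,R]$ and $D=d^\ell$. Then $N^{1/(4r)}\le D\le N^{1/r}$.

Expanding $\mB^k$ gives a system of degree $D$ whose terms are walks of length $\ell$. A walk consists of $k$ \emph{segments} of length $p$. In each segment the middle step, or the middle two steps for $\mZ$, are \emph{marked}. Marked steps lie on cycles, and two marked steps of one segment lie on different cycles. The set $X_\tau$ consists of the cycles that carry an odd number of marked steps. A segment is \emph{fresh} if none of its marked steps is on the same cycle as a marked step of another segment. We discard the walks with fewer than $k/2$ fresh segments.

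\emph{The discarded walks have small norm.} Let $\mA_C$ be the part of $\mA$ coming from $C$, and let $\mG_j=\sum_C\mA_C\mA^{j-2}\mA_C$ for $2\le j\le R$. This matrix counts, with weight $d^{-j}$, the walks of length $j$ whose first and last steps lie on a common cycle.

If a unit vector $x$ is supported on one cycle, \eqref{eq:local} gives $\|\mA^Rx\|\le\sqrt L\,d^{-R/5}\le d^{-R/6}$. By Jensen's inequality in an eigenbasis of $\mA$, we get $\|\mA^ix\|\le\|\mA^Rx\|^{i/R}\le d^{-i/6}$ for $i\le R$. Also $\sum_C\|\mA_Cy\|^2\le(2/d)\|y\|^2$ for every $y$, since $\|\mA_C\|\le2/d$ and each vertex is on at most $d/2$ cycles. Cauchy--Schwarz over the cycles now gives
\[
\|\mG_j\|\le(2/d)\,d^{-(j-2)/6}\le d^{-j/6}.
\]

Consider a discarded walk. Each segment that is not fresh is an end of an interval of at least two segments, whose first and last segments have marked steps on a common cycle. These intervals cover more than $k/2$ segments. Taking the odd-numbered or the even-numbered members of a minimal subcover, we get disjoint intervals that cover at least $k/4$ segments. In an interval of $i$ segments, the subwalk that starts and ends with the two marked steps has length at least $(i-1)p\ge ip/2$.

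So the walk contains disjoint subwalks of total length at least $\ell/8$, each counted by some $\mG_j$. There are at most $3^\ell$ choices for their positions. Thus the matrix of the discarded walks is dominated, entrywise in absolute value, by a sum of at most $3^\ell$ products of matrices $\mA$ and $\mG_j$. Each product has norm at most $d^{-\ell/48}$. For large $d$ the total is at most $D^{-1/50}$.

\emph{The other walks satisfy Lemma~\ref{lem:certsparse}.} They have $k/2\le|X_\tau|\le2k$, and $2k\le c_0\log N$ for large $d$. Let $S$ be a set of at most $\log N$ cycles, and let $U$ be the set of their vertices, so $|U|\le L\log N$. If $|X_\tau\cap S|\ge\theta|X_\tau|$ with $\theta\ge1/(2h)$, then at least $\theta k/4$ segments visit $U$. Two of these visits are $j\ge(\theta k/4-2)p\ge\theta\ell/8$ steps apart. By \eqref{eq:local}, at most $D|U|^2d^{-j/5}$ walks visit $U$ at two given times that are $j$ apart. The number of such terms $\tau$ is therefore at most
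\[
(\ell+1)^2|U|^2D^{1-\theta/40}\le D\,N^{-\theta/(160r)}\polylog N .
\]
Since $b^{-8\theta}=\Omega(N^{-\theta/(250r)})$, this proves \eqref{eq:spread}.

Apply Lemma~\ref{lem:certsparse} to the three systems together. In each case $\|\mB\|^k\le N^{-c_0}+D^{-1/50}\le D^{-c_1}$, and so $\|\mB\|\le d^{-c_1p}$.
\end{proof}

These three bounds control the error of Algorithm~\ref{alg:unit}.

\begin{theorem}\label{thm:unit}
There are constants $c,\gamma>0$ such that the following holds. Given a loopless unweighted graph with $n\le N$ vertices and degrees at most an integer $d\le N^\gamma$, one can find in $nN^{O(1/r)}$ time a circulation $z\in[-1,1]^E$ with $O(nd^{1-c})$ fractional entries and error $O(d^{-c})$.
\end{theorem}
\begin{proof}
Take $c=c_1/10$ and $\gamma=1/(400hr)$. If $d$ is bounded by a constant, $z=0$ works. Otherwise pass to the bipartite lift, double $N$, and run Algorithm~\ref{alg:unit}. Each ball has $N^{O(1/r)}$ edges, which together with the lemmas above gives the running time.

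A dense piece with $m'$ edges has at most $4m'/\lceil\sqrt d\rceil$ vertices after splitting. So it has $O(m'd^{-1/20})$ fractional entries and error $O(d^{-1/20})$. Lines 3 and 4 leave $O(\beta nd)$ further edges uncovered. By Fact~\ref{fact:basic}, it remains to show that $f=\sum_Cs_Cf_C$ has error $O(\beta)$ on the graph left after line 1.

Let $\En(x)=\En(y)=d$ in that graph. Let $\mJ$ be the diagonal projection onto the tails in $K$, so that $\Lambda_f(x,y)=-d\,x^\top\mJ\mY y$. We must show $|x^\top\mJ\mY y|=O(\beta)$.

We may subtract a constant on each expander found in line 3, and then restrict $x$ and $y$ to $K$. Each vertex of $K$ has degree at least $\beta d$ in its expander. By Cheeger's inequality we can thus arrange that $\|x\|^2,\|y\|^2\le T$, where $T=\beta^{-3}\polylog N$.

The matrix $\mW$ is self-adjoint for $\langle x,y\rangle_K=\sum_u\deg_K(u)x_uy_u$. Moreover $\beta d\|x\|^2\le\langle x,x\rangle_K\le d\|x\|^2$ and $\langle x,(\mI-\mW)x\rangle_K=\En_K(x)\le d$. Write $x=x'+x''$, where $x''$ is the part with eigenvalues at least $1/2$. Then
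\[
\|x'\|^2\le2/\beta,\qquad\En_K(x'')\le d,\qquad x''=\mP^t\hat x\ \text{ with }\ \|\hat x\|^2\le(2/\beta)^{2t}T/\beta .
\]
Decompose $y$ in the same way. Since $t\ge2$, $d$ is large and $d^t=N^{\Omega(1)}$,
\[
d^{-2c_1t}(2/\beta)^{2t}T/\beta=4^td^{-1.8c_1t+0.4c_1}\polylog N\le d^{-c_1t}\le d^{-2c_1}.
\]

As $K$ is bipartite, $\mJ\mP^t$ equals $\mP^t\mJ$ or $\mP^t(\mI-\mJ)$. Lemma~\ref{lem:three} therefore gives $|x''^\top\mJ\mY y''|\le d^{-2c_1}$. Next, if $v,v'$ are the neighbours of $u$ on $C$, then $(\mY_Cx'')_u=\pm(x''_v-x''_{v'})/d$. Hence
\[
\|\mY x''\|^2=\sum_C\|\mY_Cx''\|^2+x''^\top\mZ x''\le\frac{4\En_K(x'')}{d^2}+d^{-2c_1}=O(d^{-2c_1}),
\]
and the same holds for $y''$. Using $\mJ\mY=\mY(\mI-\mJ)$, we conclude that
\[
|x^\top\mJ\mY y|\le\|\mY\|\|x'\|\|y'\|+\|x'\|\|\mY y''\|+\|\mY x''\|\|y'\|+d^{-2c_1}=O(d^{-c_1}/\beta)=O(\beta).\qedhere
\]
\end{proof}

\section{Sparsification with general weights}\label{sec:weights}

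Sparsifying each binary digit of the weights separately, as in~\cite{CGPSSW18,STZ24}, would cost a logarithmic factor in the size. Instead we clear the digits from the least significant upwards, as in flow rounding~\cite{Coh95}. At each digit we contract short pieces of a maximum weight spanning forest. Correcting degrees through heavier edges is also the idea behind the nested partitions of~\cite{PSZZ26}.

\begin{lemma}\label{lem:round}
There are constants $c',d_0>0$ such that the following holds. Given a graph with $n$ vertices, $m\le N/2$ edges, positive weights $w$ and $d=m/n\ge d_0$, one can find in $mN^{O(1/r)}$ time a circulation $f$ of error $O(d^{-c'}+N^{-c'})$ such that $w+f$ is nonnegative and has at least $m/4$ zeros.
\end{lemma}
\begin{proof}
In this proof $w$ and $\En$ always refer to the initial weights, and $c,\gamma$ are from Theorem~\ref{thm:unit}. Let $T$ be a maximum weight spanning forest, and give each $t\in T$ the \emph{length} $w_t^{-1/2}$. An edge $e\notin T$ has \emph{class} $a$ if $w_e\in(2^{a-1},2^a]$. Its ends are then connected in $T_a=\{t\in T:w_t>2^{a-1}\}$.

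\emph{Truncation.} Let $J=\lceil3\log N\rceil$. Round the weight of each edge of class $a$ down to a multiple of $2^{a-J}$, by pushing flow around the cycle it forms with $T_a$. For a unit flow around this cycle, $|\Lambda(x,y)|$ is at most the product of the total variations of $x$ and $y$ along the cycle. That product is at most $n2^{1-a}\sqrt{\En(x)\En(y)}$. So the truncation has error $2mn2^{-J}\le1/N$. It changes the weight of each $t\in T$ by at most $w_t/N$.

\emph{Stages.} We run stages $j=J,J-1,\dots,0$. Initially all edges outside $T$ are \emph{live}. Before stage $j$, each live edge of class $a$ has a current weight in $[0,2^a]$ that is a multiple of $2^{a-j}$. Let $F_a$ be the set of those for which the multiple is odd. Put
\[
\Delta=\lfloor\min\{d^{1/2}2^{j/6},N^\gamma\}\rfloor,\qquad\rho=\Delta/d,\qquad
\theta=2^{-j}\Delta\rho^2\le d^{-1/2}2^{-j/2}.
\]

In each component of $T_a$, fix an Euler tour and one visit to each vertex. List the endpoints of the edges of $F_a$, with multiplicity, in the order of the tour. Cut the list greedily into \emph{groups} of at most $\Delta$ endpoints, each spanning a part of the tour of length at most $\rho2^{-a/2}$. For an endpoint $u$, let $\bar u$ be the first vertex of its group.

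The edges of $F_a$ form an unweighted graph $K_a$ on the groups, with degrees at most $\Delta$. Set $z_e=1$ on its loops. Delete the loops and then the isolated vertices, and apply Theorem~\ref{thm:unit} to define the rest of $z$. In stage 0, negate $z$ if necessary so that at least half of its $\pm1$ entries are $-1$.

For each $e=(u,v)\in F_a$, send $2^{a-j}z_e$ units from $\bar u$ to $u$ in the forest, then along $e$, and then from $v$ to $\bar v$ in the forest. The sum of these flows is a circulation, because $z$ is one on $K_a$. The weight of $e$ stays nonnegative. If $z_e$ is fractional, $e$ ceases to be live. For $j\ge1$ this establishes the condition for the next stage. After stage 0, at least half of the live edges have weight zero.

\emph{Few edges cease to be live.} A component with $k$ endpoints and tour length $\lambda$ has at most $1+k/\Delta+\lambda2^{a/2}/\rho$ groups. If it has only one group, it contributes only loops. So it contributes at most $2(k/\Delta+\lambda2^{a/2}/\rho)$ vertices to the call of Theorem~\ref{thm:unit}. Summing a geometric series for each forest edge,
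\[
\sum_a\sum_{t\in T_a}2^{a/2}w_t^{-1/2}=O(n).
\]
The calls in one stage thus have $O(m/\Delta+n/\rho)=O(m/\Delta)$ vertices in total, and produce $O(m\Delta^{-c})$ fractional entries. Over all stages, $\sum_j\Delta^{-c}=O(d^{-c/2}+N^{-\gamma c}\log N)$. For large $d_0$ and $N$, at least $m/2$ edges stay live, and so at least $m/4$ edges vanish.

\emph{The forest weights stay positive.} For a given stage and class, an edge $t\in T$ occurs twice on a tour. So it lies on at most $2\Delta$ of the forest paths. Each path has length at most $\rho2^{-a/2}$, so $t$ is used only by classes with $2^a\le\rho^2w_t$. In one stage its weight therefore changes by at most $4\theta w_t$. Over all stages, $\sum_j\theta=O(d^{-1/2})$.

\emph{The error of a stage.} Let $p_e(x)$ be the total variation of $x$ along the two forest paths of $e\in F_a$. By Cauchy--Schwarz, $p_e(x)^2\le2\rho2^{-a/2}\sum_tw_t^{1/2}(\nabla_tx)^2$, with the sum over these paths. Together with the previous paragraph, and with $w_e>2^{a-1}$, this gives
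\begin{equation}\label{eq:paths}
\sum_a2^{a-j}\sum_{e\in F_a}p_e(x)^2=O(\theta)\,\En(x),\qquad
\sum_a2^{a-j}\sum_{e\in F_a}(\nabla_ex)^2\le2\En(x).
\end{equation}

Suppose first that each flow were sent along a direct edge $(\bar u,\bar v)$. Since $|x_{\bar u}-x_{\bar v}|\le|\nabla_ex|+p_e(x)$, Theorem~\ref{thm:unit} and \eqref{eq:paths} would bound $|\Lambda(x,y)|$ by $O(\Delta^{-c})\sqrt{\En(x)\En(y)}$.

A unit flow along the actual route differs from one along the direct edge by a circulation. To evaluate $\Lambda$ on this difference, shift $x$ so that $x_{\bar u}=0$. The direct edge then contributes zero, and the route contributes at most
\[
p_e(x)\,|\nabla_ey|+\bigl(p_e(x)+|\nabla_ex|\bigr)\,p_e(y).
\]
By \eqref{eq:paths} and Cauchy--Schwarz, these terms, weighted by $2^{a-j}$, sum to $O(\sqrt\theta)\sqrt{\En(x)\En(y)}$. So the stage has error $O(\Delta^{-c}+\sqrt\theta)$. The sum over all stages is $O(d^{-c/2}+d^{-1/4}+N^{-\gamma c}\log N)$.

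\emph{Running time.} Insert the edges of $T$ in order of decreasing weight into Euler tour trees~\cite{HK99}, kept as balanced search trees with sums of lengths. For each nonempty class $a$, read off the positions of its endpoints when $T_a$ is complete. This takes $O(m\log m)$ time. The flow on $T$ is determined by the changes on the other edges, so we compute it once at the end, in $O(m)$ time. The remaining work is sorting and the calls to Theorem~\ref{thm:unit}, in $J+1$ stages.
\end{proof}

We now state and prove the main result in its general form. Let $\mA_{\vec G}$ be the weighted adjacency matrix, and let $\mD_{\rm out}$ and $\mD_{\rm in}$ be the diagonal matrices of weighted out-degrees and in-degrees.

\begin{theorem}[Theorems~\ref{thm:sparse} and~\ref{thm:main}, general form]\label{thm:formal}
For every constant $\delta>0$ there are a constant $C$ and a deterministic algorithm with the following guarantee. Given any directed graph $\vec G$ with positive weights and $\eps\in(0,1/2]$, it returns in $O(m^{1+\delta})$ time a reweighted subgraph $\vec H$ with $O(n\eps^{-C})$ edges and the same weighted in-degrees and out-degrees, such that for all $x,y$,
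\begin{equation}\label{eq:sv}
|x^\top(\mA_{\vec H}-\mA_{\vec G})y|\le\frac\eps2
\sqrt{x^\top(\mD_{\rm out}-\mA_{\vec G}\mD_{\rm in}^+\mA_{\vec G}^\top)x}\,
\sqrt{y^\top(\mD_{\rm in}-\mA_{\vec G}^\top\mD_{\rm out}^+\mA_{\vec G})y}.
\end{equation}
If $\vec G$ is Eulerian, then $\vec H$ is an $\eps$-Eulerian sparsifier. If the weights are polynomially bounded integers, such an $\vec H$ can also be found in $O(m\eps^{-C}+n^{1+\delta})$ time.
\end{theorem}
\begin{proof}
Choose $r=\Theta(1/\delta)$ large enough, and then $C$ large enough in terms of $r$. If $\eps\le n^{-1/C}$, the input has at most $n^2\le n\eps^{-C}$ edges, and we return it. Otherwise pass to the bipartite lift, which has $2n$ vertices, and put $N=2n^2$.

Apply Lemma~\ref{lem:round} repeatedly while more than $C_1n\eps^{-1/c'}$ edges remain, where $C_1$ is a large constant. The number of edges decreases geometrically. So the total time is $mn^{O(1/r)}$, which is $O(m^{1+\delta})$ because $n\le2m$. The errors sum to $O(C_1^{-c'}\eps+N^{-c'}\log N)\le\eps/8$.

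For the second running time, first apply Theorem~\ref{thm:dense} to the lift, with error $\eps/8$. This takes $m\eps^{-O(1)}$ time and leaves $O(n^{1+4/r})$ edges. The rounds of Lemma~\ref{lem:round} then take $n^{1+O(1/r)}=O(n^{1+\delta})$ time.

In both cases, Fact~\ref{fact:basic} shows that the total change $f$ is a circulation of error $\eps/2$ on the lift. It therefore preserves all in-degrees and out-degrees. It also has error $\eps/2$ on $\vec G$, which is the claim for Eulerian graphs.

For \eqref{eq:sv}, place $x$ on the tail copies, and extend it to each head copy by the weighted average of the neighbours. Place $y$ on the head copies and extend it in the same way. The values of $\En$ on these two extensions are the two quadratic forms on the right of \eqref{eq:sv}, and $|\Lambda_f|$ on them is the left side.
\end{proof}

Inequality \eqref{eq:sv} is singular value approximation in the sense of~\cite{APPSV23}. Applied to an arbitrary orientation of an undirected graph, the same algorithm gives a degree-preserving $(1\pm\eps)$ spectral sparsifier, since $\En_{w+f}(x)-\En_w(x)=2\Lambda_f(x,x)$.

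\end{document}
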